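\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}
\def\M{\mathcal{M}}\def\Ol{\mathcal{O}}\def\K{\mathcal{K}}
\def\T{\mathcal{T}}\def\W{\mathcal{W}}\def\A{\mathcal{A}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Sp{\mathrm{Sp}}\def\SO{\mathrm{SO}}
\def\Spec{\mathrm{Spec}\,}\def\Spf{\mathrm{Spf}\,}\def\Lie{\mathrm{Lie}\,}
\def\Sh{\mathrm{Sh}}\def\Gal{\mathrm{Gal}}
\def\lan{\langle}\def\ran{\rangle}\def\ov{\overline}

\begin{document}

\title{On the local monodromy of Rapoport-Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every unramified local Shimura datum and every prime $p$, we determine the geometric $p$-adic monodromy group of the tube of each closed point of the associated Rapoport-Zink space. The group depends only on the Newton point. In the Hodge-Newton irreducible case it is the image of $G^{sc}(\Z_p)$. We deduce the fibers of the normalized integral models of Shimura varieties of abelian type, at any level inside a hyperspecial subgroup. In particular, the Katz-Mazur description of the mod $p$ points of the modular curve of level $p^n$ extends to Siegel varieties. We also compute the local monodromy of polarized K3 surfaces.
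\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic fact about modular curves is that adding a symplectic level $p^n$ structure gives a cover which is totally ramified at the supersingular points. Over an ordinary point, the cover remembers only the \'etale quotient of the $p^n$-torsion, cf.\ \cite{KM} chapter 13. The proof uses Drinfeld level structures, which are special to one-dimensional formal groups. For other Shimura varieties one obtains integral models at deeper level by normalization, and then it is no longer clear what the points of the special fiber are. This is a local question: one needs the monodromy of the universal $p$-adic local system on the deformation space of a point. In this paper we answer it for all unramified groups.

Put $k=\ov{\F}_p$, $W=W(k)$, $L=W[1/p]$. Let $\sigma$ be the Frobenius and $C$ the completion of $\ov L$. Let $(G,[b],\{\mu\})$ be an unramified local Shimura datum: $G$ is a reductive group over $\Z_p$, $\mu$ is minuscule, and $[b]\in B(G,\mu)$. Attached to it are the affine Deligne-Lusztig variety
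\[X_\mu^G(b)=\{g\in G(L)/G(W)\mid g^{-1}b\sigma(g)\in G(W)\mu(p)G(W)\}\]
and the tower of local Shimura varieties $(\M_K)_{K\subset G(\Z_p)}$, cf.\ \cite{RV,SW}. For data of EL/PEL, Hodge or abelian type, this is the Rapoport-Zink tower of \cite{RZ,Kim,Sh}. Each $x\in X^G_\mu(b)$ has a tube $D_x\subset\M_{G(\Z_p),C}$, the generic fiber of the deformation space of $x$. It is an open polydisc. The tower restricts to a $G(\Z_p)$-torsor on $D_x$, whose monodromy group
\[\Gamma_x\subset G(\Z_p)\]
is well defined up to conjugacy.

Fix a maximal torus and a Borel subgroup $T\subset B$ over $\Z_p$, with absolute roots $\Sigma$ and simple roots $\Delta$. Take $\mu$ dominant. Let $\ov\mu$ be its Galois average and $\nu$ the dominant Newton point of $b$. Write
\[\ov\mu-\nu=\sum_{\alpha\in\Delta}m_\alpha\alpha^\vee,\qquad I=\{\alpha\in\Delta\mid m_\alpha>0\}.\]
Let $\Sigma_I$ be the set of roots in the span of $I$, and put
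\[\Psi_b=\Sigma_I\cup\{\alpha\in\Sigma\mid\lan\alpha,\nu\ran<0\}.\]
Let $\rho:G^{sc}\to G$ be the simply connected cover of the derived group. The root groups $U_\alpha$, $\alpha\in\Psi_b$, generate a smooth $\Z_p$-subgroup $N_b\subset G^{sc}$. Set
\[\Gamma_b=\rho\big(N_b(\Z_p)\big).\]

\begin{theorem}\label{T:main}
Let $p$ be any prime and $(G,[b],\{\mu\})$ any unramified local Shimura datum. For every $x\in X^G_\mu(b)$, the group $\Gamma_x$ is conjugate to $\Gamma_b$. Thus the preimage of $D_x$ in $\M_{K,C}$ has set of connected components
\[\Gamma_b\backslash G(\Z_p)/K.\]
In particular, if $(b,\mu)$ is Hodge-Newton irreducible, i.e.\ $I=\Delta$, then $\Gamma_x=\rho(G^{sc}(\Z_p))$.
\end{theorem}

The groups $E_6$ and $E_7$ are included. The last case covers every basic $b$, provided $\mu$ is nontrivial on each $\Q_p$-simple factor of $G^{ad}$. Note that $\Gamma_x$ is independent of the Ekedahl-Oort type of $x$.

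For $G=\GL_n$ there are earlier results. Strauch \cite{St} treated the Lubin-Tate spaces. Lau \cite{Lau} determined the Galois image for the universal deformation of any bi-infinitesimal $p$-divisible group, by reduction to dimension one; see also Tian \cite{Ti} in characteristic $p$. For general $G$, the connected components of the \emph{whole} tower, the subject of a conjecture in \cite{RV} discussed in \cite{Sh} 3.4, are known by \cite{Ch,CKV,Gl,GL,GLX}. These results give no lower bound for the monodromy of a single tube. Conversely, Theorem \ref{T:main} gives a short proof of one of their main assertions, see Corollary \ref{C:tower}.

Our main global consequence is the following; the setting is made precise in subsection 5.1.

\begin{theorem}\label{T:global}
Let $p>2$, and let $S$ be the integral canonical model over $W$ of a Shimura variety of abelian type of level $G(\Z_p)K^p$. For an open subgroup $K\subset G(\Z_p)$, let $S_K$ be the normalization of $S_{\Ol_{\ov L}}$ in $\Sh_{KK^p,\ov L}$. If $x\in S(k)$ lies in the Newton stratum of $b$, then the set of points of $S_K$ over $x$ is $\Gamma_b\backslash G(\Z_p)/K$, compatibly with changes of $K$.
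\end{theorem}

\begin{corollary}\label{C:intro} Assume $p>2$.
\begin{enumerate}
\item Let $\A$ be the moduli space over $W[\zeta_{p^n}]$ of principally polarized abelian varieties of dimension $g$ with neat level prime to $p$. Let $\A(p^n)$ be its normalization in the space of symplectic level $p^n$ structures. The points of $\A(p^n)$ over $(A,\lambda)\in\A(k)$ correspond bijectively to the surjections $(\Z/p^n)^{2g}\to A[p^n](k)$ with coisotropic kernel. In particular there is only one if $A$ has $p$-rank zero.
\item Let $X$ be a K3 surface over $k$ of height $h$, with a primitive polarization of degree prime to $p$. Consider the geometric monodromy of the primitive $p$-adic cohomology on its polarized deformation space. If $h=\infty$, it is the image of $\mathrm{Spin}_{21}(\Z_p)$, whatever the Artin invariant. If $h<\infty$, it is $\SL_h(\Z_p)\ltimes U_h(\Z_p)$, where $U_h$ is the unipotent radical of the stabilizer in $\SO_{21}$ of an isotropic summand of rank $h$.
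\end{enumerate}
\end{corollary}

Here is the idea of the proof of Theorem \ref{T:main}. By Ito's deformation theory \cite{Ito} and tilting, the tower over $D_x$ becomes an explicit Lang torsor over $k[[u,t_1,\dots,t_d]][1/u]$. Its shape gives $\Gamma_x\subset\Gamma_b$. The opposite inclusion takes three steps.
\begin{itemize}
\item The geometric inertia group along $u=0$ is the unipotent radical of the $\mu$-ordinary parabolic subgroup.
\item Modulo $p$, any group generated by unipotent radicals has a parabolic normalizer.
\item If the monodromy modulo $p$ lies in this parabolic subgroup, then the Hodge and Newton points of $x$ touch at the corresponding vertices.
\end{itemize}
We use that the deformation space is smooth. Parahoric base levels and non-minuscule $\mu$ are not treated.

Section 2 contains the group theory. In section 3 we pass to Lang torsors and prove the upper bound. In section 4 we study the ramification along $u=0$ and prove Theorem \ref{T:main}. Section 5 contains the global applications.

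\section{Groups generated by unipotent radicals}

For a $\sigma$-stable subset $J\subset\Delta$, let $P_J=M_JU_J$ be the parabolic subgroup containing the \emph{opposite} Borel $B^-$ whose Levi subgroup $M_J\supset T$ has roots $\Sigma_J$. Let $\W_J$ be the relative Weyl group of $M_J$, and $M_J^{sc}\subset G^{sc}$ the subgroup generated by its root groups. We identify unipotent radicals in $G$ with their lifts to $G^{sc}$, and let $G$ act on $G^{sc}$ by conjugation. Put
\[J_0=\{\alpha\in\Delta\mid\lan\alpha,\ov\mu\ran=0\},\qquad J_b=I\cup\{\alpha\in\Delta\mid\lan\alpha,\nu\ran=0\},\]
and write $P=MU$ for $P_{J_0}$. The set of roots of $U$ is $\Sigma(U)=\{\alpha\mid\lan\alpha,\ov\mu\ran<0\}$. All $\sigma^i\mu$ are dominant, so $\mu$ is central in $M$, and $\Sigma(U)$ is the union of the $\sigma$-orbits meeting
\[\Sigma_\mu=\{\alpha\in\Sigma\mid\lan\alpha,\mu\ran=-1\}.\]

\subsection{The group $N_b$}

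\begin{lemma}\label{L:roots}
\begin{enumerate}
\item We have $N_b=M_I^{sc}\ltimes U_{J_b}$. This group is smooth with connected fibers, and is normalized by $P_{J_b}$.
\item We have $\Psi_b=\W_I\cdot\Sigma(U)$. In particular $U\subset N_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha\in J_b\setminus I$ we have
\[0\le\lan\alpha,\ov\mu\ran=\sum_{\beta\in I}m_\beta\lan\alpha,\beta^\vee\ran\le0.\]
So $J_b\setminus I$ is orthogonal to $I$, $\ov\mu$ and $\nu$. The roots of $U_{J_b}$ pair negatively with $\nu$. This gives (1), and shows that $\Psi_b$ is $\W_I$-stable and contains $\Sigma(U)$.

Conversely, suppose $\lan\alpha,w\ov\mu\ran\ge0$ for all $w\in\W_I$. We must show $\alpha\notin\Psi_b$. The vectors $\ov\mu$ and $\nu$ are dominant and $\sigma$-invariant, and their difference is a nonnegative sum of positive coroots of $M_I$. So $\nu$ is in the convex hull of $\W_I\ov\mu$, and $\lan\alpha,\nu\ran\ge0$.

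Suppose $\alpha\in\Sigma_I$. Let $I'\subset I$ be the $\sigma$-orbit of connected components supporting $\alpha$. The $\W_I$-conjugates of the relative root of $\alpha$ sum to zero, and they span the relative roots of $M_{I'}$. Hence $\ov\mu$ is orthogonal to $I'$. If $\delta$ is the half sum of the positive roots in $\Sigma_{I'}$, then
\[0<\sum_{\beta\in I'}m_\beta=\lan\delta,\ov\mu-\nu\ran=-\lan\delta,\nu\ran\le0,\]
a contradiction.
\end{proof}

The \emph{level} of $\alpha\in\Sigma(U)$ is the sum of the coefficients of $-\alpha$ at the simple roots outside $J_0$. Let $U^i$ be generated by the root groups of level at least $i$. The quotients $U^i/U^{i+1}$ are vector groups over $\Z_p$. Put $V=U/U^2$.

\begin{lemma}\label{L:frattini}
A closed subgroup of $U(\Z_p)$ which maps onto $V(\F_p)$ equals $U(\Z_p)$.
\end{lemma}

\begin{proof}
We claim that the image of the commutator pairing $V\times U^i/U^{i+1}\to U^{i+1}/U^{i+2}$ spans the target. This can be checked over $W$, one simple factor at a time. A factor which meets $U$ nontrivially has a nonzero minuscule coweight, so it is simply laced or of type $B$ or $C$. In the first case every root of level $i+1$ is a sum of roots of levels $1$ and $i$, and the structure constants are $\pm1$. In the second case there is a unique minuscule node, so only level $1$ occurs.

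It follows that $U^2(\Z_p)$ is the closed commutator subgroup. Hence $V(\F_p)$ is the Frattini quotient of the pro-$p$ group $U(\Z_p)$.
\end{proof}

\subsection{Parabolic normalizers}
For subgroups of $G(\Z_p)$ or $G^{sc}(\Z_p)$, a bar denotes the image modulo $p$.

\begin{proposition}\label{P:group}
Let $\Gamma\subset G(\Z_p)$ be a subgroup. Let $H\subset G^{sc}(\Z_p)$ be the closed subgroup generated by the $\Gamma$-conjugates of $U(\Z_p)$. There exist $y\in P(\F_p)$ and a $\sigma$-stable $J\subset\Delta$ such that:
\begin{enumerate}
\item $y^{-1}\ov\Gamma y\subset P_J(\F_p)$;
\item if $I\subset J$, then for each $n\ge1$ the image of $H$ in $G^{sc}(\Z/p^n)$ has at least $|N_b(\Z/p^n)|$ elements.
\end{enumerate}
\end{proposition}

\begin{proof}
Say that a subgroup of $G^{sc}(\F_p)$ is \emph{adapted} to a parabolic subgroup $R\subset G_{\F_p}$ if it is normalized by $R(\F_p)$ and contains $U_R(\F_p)$, where $U_R$ is the unipotent radical.

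Let $H_1,H_2$ be adapted to $R_1,R_2$. The groups $R_1,R_2$ contain a common maximal split torus, and are defined by cocharacters $\lambda_1,\lambda_2$ of it. Let $R\subset R_1$ be defined by $r\lambda_1+\lambda_2$ with $r\gg0$. Every relative root group of $U_R$ lies in $U_{R_1}$ or in $U_{R_2}$, and the centralizer of $r\lambda_1+\lambda_2$ lies in $R_1\cap R_2$. Therefore $\lan H_1,H_2\ran$ is adapted to $R$.

Now $U(\F_p)$ is adapted to $P$, and $\ov H$ is generated by finitely many of its conjugates. So $\ov H$ is adapted to some $R\subset P$. Choose $y\in P(\F_p)$ with $y^{-1}Ry\supset B^-$, and conjugate $\Gamma$ and $H$ by a lift of $y$ to $P(\Z_p)$. This preserves $U(\Z_p)$. The normalizer of $\ov H$ in $G(\F_p)$ now contains $B^-(\F_p)$. By the theory of Tits systems it equals $P_J(\F_p)$ for some $J$. It contains $\ov\Gamma$, which proves (1).

Assume $I\subset J$. By Lemma \ref{L:roots} (2), $\ov H$ contains the $\F_p$-points of all relative root groups of $N_b$. These generate $N_b(\F_p)$, since $M_I^{sc}$ is simply connected. So $\ov H\supset N_b(\F_p)$.

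For $j\ge1$, the elements of $H$ congruent to $1$ modulo $p^j$, taken modulo $p^{j+1}$, form a subspace $\mathfrak h_j\subset\Lie G^{sc}_{\F_p}$. It contains $\Lie U_{\F_p}$ and is stable under $N_b(\F_p)$. By Lemma \ref{L:roots} (2) again, $\mathfrak h_j\otimes k$ contains the root vectors $e_\alpha$, $\alpha\in\Psi_b$.

For $\alpha\in I$, take an $\F_p$-point $z$ of the relative root group containing $U_{-\alpha}$, with nonzero $U_{-\alpha}$-coordinate. Then $\mathrm{Ad}(z)e_\alpha$ is a nonzero multiple of $d\alpha^\vee(1)$ plus root vectors from $\Sigma_I$. So $\mathfrak h_j\otimes k$ contains the vectors $d\alpha^\vee(1)$, $\alpha\in I$. They are linearly independent because $G^{sc}$ is simply connected. Hence $\dim\mathfrak h_j\ge|\Psi_b|+|I|=\dim N_{b,\F_p}$ for all $j$, and (2) follows.
\end{proof}

\section{Tubes and Lang torsors}

\subsection{The universal deformation}
Fix $x\in X^G_\mu(b)$. The Levi subgroup $M_{J_b}$ contains the centralizer of $\nu$, and $\ov\mu-\nu$ lies in the span of its coroots. The Hodge-Newton decomposition (\cite{Ko}, \cite{CKV} 2.5) then gives $X^G_\mu(b)=X^{M_{J_b}}_\mu(b)$ for a suitable representative $b\in M_{J_b}(L)$. So the Frobenius of the $F$-crystal at $x$ can be written as
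\[b_x=\mu(p)g_0,\qquad g_0\in M_{J_b}(W).\]

Let $U_\mu=\prod_{\alpha\in\Sigma_\mu}U_\alpha$, with coordinates $t=(t_\alpha)$ and tautological point $n(t)$. Let $Q\subset G_W$ be the parabolic subgroup with roots $\lan\alpha,\mu\ran\ge0$, so that $\Lie G_W=\Lie Q\oplus\Lie U_\mu$. Equip $\mathfrak S=W[[u,t]]$ with the Frobenius lift $\varphi$ raising $u$ and the $t_\alpha$ to the $p$-th power. Put
\[E=p-u,\qquad \Phi=\mu(E)\,n(t)\,g_0\in G(\mathfrak S[1/E]).\]

We use the following result of Ito (\cite{Ito} Theorems 1.1.3 and 1.1.8, and sections 4 and 5), modeled on a construction of Faltings \cite{Fa}. It holds for all $p$ and all reductive $G$ over $\Z_p$.

\begin{theorem}[Ito]\label{T:Ito}
The $G$-Breuil-Kisin module over $(\mathfrak S,E)$ with Frobenius $\Phi\varphi$ defines a universal deformation of the $G$-$\mu$-display $b_x$ over $R_x=\mathfrak S/E=W[[t]]$. It identifies $\Spf R_x$, with its $G$-shtuka, with the formal completion at $x$ of the integral local Shimura variety.
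\end{theorem}

Ito's criterion for universality is surjectivity of the Kodaira-Spencer map. For $\Phi$ this map is $\Lie U_{\mu,k}\to\Lie G_k/\Lie Q_k$.

\subsection{Passage to characteristic $p$}
Put $A=k[[u,t]]$ and $F=k((u))$. Teichm\"uller lifts of $u$ and $t_\alpha$ give a $\varphi$-equivariant map $\mathfrak S\to W(A^{perf})$. For a perfect $A[1/u]$-algebra $A'$ set
\[\T(A')=\{h\in G(W(A'))\mid\Phi\varphi(h)=h\}.\]
By Lang's theorem this defines a pro-\'etale $G(\Z_p)$-torsor over $\Spec A[1/u]$. Let $\Gamma$ be its monodromy group, and $\Gamma^0$ its monodromy group over $A[1/u]\otimes_F\ov F$. Then $\Gamma^0$ is a closed normal subgroup of $\Gamma$.

\begin{lemma}\label{L:tilt}
The groups $\Gamma_x$ and $\Gamma^0$ are conjugate in $G(\Z_p)$.
\end{lemma}

\begin{proof}
Let $D_\infty\to D_x$ be the perfectoid cover obtained by extracting all $p$-power roots of the $t_\alpha$. This map is open and closed, also after finite \'etale base change, and there is only one point over $t=0$. So a connected finite \'etale cover of $D_x$ stays connected over $D_\infty$. Thus $\Gamma_x$ is the monodromy group over $D_\infty$.

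Embed $F$ in $C^\flat$ by $u\mapsto p^\flat$. The tilt of $D_\infty$ is the perfection of the open polydisc over $C^\flat$ with coordinates $t$. The local system of a shtuka is its sheaf of Frobenius invariants. So by Theorem \ref{T:Ito}, our torsor on $D_\infty$ tilts to the pullback of $\T$.

It remains to compare the algebraic and analytic monodromy of $\T$ modulo $p^n$. Choose a finite separable extension $F'/F$ such that the connected components of this finite cover of $\Spec\Ol_{F'}[[t]][1/u]$ stay connected over $\ov F$ and have $F'$-points over $t=0$. The normalization of $\Ol_{F'}[[t]]$ in a component is a normal complete local domain. Its rigid generic fiber is connected by \cite{dJ} Theorem 7.4.1. It has a rational point, so it remains connected over $C^\flat$.
\end{proof}

\begin{proposition}\label{P:upper}
There is a $G(\Z_p)$-conjugate $N'$ of $N_b$ such that $\Gamma^0\subset\rho(N'(\Z_p))$.
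\end{proposition}

\begin{proof}
By Lang's theorem there is $h_0\in M_{J_b}(W(\ov F))$ with $\mu(E)g_0\varphi(h_0)=h_0$. Then
\[h_0^{-1}\Phi\varphi(h_0)=\big(g_0\varphi(h_0)\big)^{-1}\,n(t)\,\big(g_0\varphi(h_0)\big).\]
By Lemma \ref{L:roots}, the right hand side is the image of a point of $N_b$. Hence over $\ov F$ the torsor $\T$ is induced from a Lang torsor for $N_b$.
\end{proof}

\section{Ramification along the special fiber}

Let $\Ol$ be the strict henselization of the discrete valuation ring $A_{(u)}$, with fraction field $\K$ and residue field $\kappa$. The field $\kappa$ is a separable closure of $\mathrm{Frac}\,k[[t]]$, so the $dt_\alpha$ form a basis of $\Omega_\kappa$.

\subsection{A normal form}

\begin{lemma}\label{L:normal}
There exist $h_1\in G(W(\Ol^{perf}))$ and $n_1\in U_\mu(W(\Ol^{perf}))$ with
\[h_1^{-1}\Phi\varphi(h_1)=\mu(E)\,n_1,\]
whose reductions modulo $p$ are defined over $\Ol$. If $s_\alpha\in\Ol$ are the coordinates of $n_1$ modulo $p$, then their residues $\ov s_\alpha\in\kappa$ have linearly independent differentials.
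\end{lemma}

\begin{proof}
For a point $a$ of $Q$ put $a^*=\mu(E)a\mu(E)^{-1}$. This is defined without inverting $E$. It suffices to solve
\begin{equation}\label{E:solve}
a\,n_1\,\varphi(a^*)^{-1}=n(t)g_0,\qquad a\in Q,\ n_1\in U_\mu,
\end{equation}
and to take $h_1=a^*$.

First work modulo $(p,u)$. Then $a^*$ is the Levi component of $a$, and $a\cdot g=ag\varphi(a^*)^{-1}$ is an action of $Q_k$ on $G_k$. Since $\varphi$ has zero differential, both maps
\[Q_k\times U_{\mu,k}\to G_k,\qquad(a,n)\mapsto a\cdot n,\qquad(a,n)\mapsto a\cdot(ng_0)\]
are \'etale. Their images are open and $Q_k$-stable, and they meet. So
\[Y=\{(a,n_1,n)\in Q_k\times U_{\mu,k}\times U_{\mu,k}\mid a\cdot n_1=ng_0\}\]
is nonempty. It is \'etale over $U_{\mu,k}$ through $n$, by the first map, and through $n_1$, by the second. The point $n(t)\in U_\mu(\kappa)$ lies over the generic point, so it lifts to $Y(\kappa)$. This solves \eqref{E:solve} over $\kappa$, and the $d\ov s_\alpha$ have the same span as the $dt_\alpha$.

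Modulo $p$, the left side of \eqref{E:solve} is an \'etale morphism of $\Ol$-schemes, for the same reason. So the solution lifts to $\Ol$.

Finally, to lift a solution from $W_j(\Ol^{perf})$ to $W_{j+1}(\Ol^{perf})$, we correct $(a,n_1)$ by a tangent vector $X\in\Lie Q\oplus\Lie U_\mu$. The equation for $X$ has the form $l_0(X)+l_1(X)=c$, with $l_0$ linear and invertible and $l_1$ Frobenius-linear. It defines an \'etale scheme with nonempty geometric fibers. Hence it has a solution in the strictly henselian ring $\Ol^{perf}$.
\end{proof}

Let $Z$ be the maximal central torus of $M$. The cocharacter $\mu$ factors through $Z_W$. Embed $\ov F$ in $\ov\K$. By Lang's theorem we can choose $\tau\in Z(W(\ov F))$ and $q\in U(W(\ov\K))$ with
\[\mu(E)\varphi(\tau)=\tau,\qquad\varphi(\tau)^{-1}n_1\varphi(\tau)\,\varphi(q)=q.\]
Then
\[h=h_1\tau q\in\T(\ov\K).\]
From now on we use this point to regard $\Gamma^0\subset\Gamma$ as subgroups of $G(\Z_p)$.

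\subsection{The inertia group}

\begin{proposition}\label{P:inertia}
The absolute Galois group of $\K\ov F$ has image $U(\Z_p)$. In particular $U(\Z_p)\subset\Gamma^0$.
\end{proposition}

\begin{proof}
This Galois group fixes $h_1$ and $\tau$, so its image lies in $U(\Z_p)$. Suppose the image is smaller. By Lemma \ref{L:frattini}, it is killed by a nonzero linear form $\ell$ on $V_{\F_p}$.

Work modulo $p$. The element $z=\ell(q)$ satisfies
\begin{equation}\label{E:AS}
z-z^p=\sum_{\alpha\in\Sigma_\mu}\ell_\alpha c_\alpha s_\alpha,\qquad c_\alpha=\alpha(\varphi(\tau))^{-1},
\end{equation}
where $\ell_\alpha\in k$ is the restriction of $\ell$ to $U_\alpha$. By assumption there is a finite separable extension $F'/F$ containing the $c_\alpha$ with $z\in\K F'$.

Since $\ell$ is defined over $\F_p$, the set of roots on which it is nonzero is $\sigma$-stable. This set therefore meets $\Sigma_\mu$, so some $\ell_\alpha$ in \eqref{E:AS} is nonzero.

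Normalize the valuation by $v(u)=1$, and let $\lambda\in X_*(T)_\Q$ be the valuation of $\varphi(\tau)$. Applying $\varphi$ to the equation of $\tau$ gives $\lambda=p\sigma\mu+p\sigma\lambda$. Hence, for $\alpha\in\Sigma_\mu$,
\[\lambda=-\sum_{i\ge0}p^{-i}\sigma^{-i}\mu,\qquad v(c_\alpha)=\sum_{i\ge0}p^{-i}\lan\alpha,\sigma^{-i}\mu\ran\le-1.\]

A uniformizer $\pi$ of $F'$ is also a uniformizer of $\K F'$, whose residue field is still $\kappa$. So the right side of \eqref{E:AS} has the form $\pi^{-r}f$, where $r>0$ and $f$ is integral with residue $\ov f=\sum e_\alpha\ov s_\alpha$, for some $e_\alpha\in k$ not all zero. By Lemma \ref{L:normal}, $d\ov f\ne0$. But comparing leading terms in \eqref{E:AS} shows that $p\mid r$ and $\ov f\in\kappa^p$. This is a contradiction.
\end{proof}

\subsection{Parabolic monodromy and the Newton point}
The next proposition carries information from the generic point of $u=0$ to the closed point.

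\begin{proposition}\label{P:HN}
Suppose $y^{-1}\ov\Gamma y\subset P_J(\F_p)$ for some $y\in P(\F_p)$. Then $I\subset J$.
\end{proposition}

\begin{proof}
Let $\chi$ be the sum of the positive roots outside $\Sigma_J$. It is dominant and $\sigma$-invariant, and for $\alpha\in\Delta$ we have $\lan\chi,\alpha^\vee\ran=0$ exactly when $\alpha\in J$. Let $\Lambda$ be a $G$-stable $\Z_p$-lattice in the irreducible representation of lowest weight $-\chi$. Let $e$ generate its lowest weight space. The line $\Z_pe$ is stable under $P_J$. The least weight of $\mu$ on $\Lambda_W$ is $m=-\lan\chi,\mu\ran$, so $E^{-m}\Phi$ preserves $\Lambda\otimes\mathfrak S$.

Work modulo $p$, so that $E=-u$. The vector $ye$ lies in the sum of the weight spaces with weights in $-\chi+\Z J_0$. On this sum $U$ acts trivially and $Z$ acts through $-\chi$. Hence $hye$ spans the same line as $w'=h_1ye$. The vector $w'$ is primitive in $\Lambda\otimes\Ol$, and
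\[\Phi\varphi(w')=h_1\mu(E)n_1ye=E^mw'.\]

By hypothesis this line is Galois stable, so it is defined over $\mathrm{Frac}\,A$. As $A$ is factorial, it has a generator $w\in\Lambda\otimes A$ with coprime coordinates. Write $\Phi\varphi(w)=cw$ with $c\in\mathrm{Frac}\,A$. The coordinates of $\varphi(w)$ are coprime too, and $\Phi$ is invertible over $A[1/u]$. So $c$ is a unit at every height one prime other than $(u)$. At $(u)$ it has valuation $m$, because $w\in\Ol^\times w'$. Therefore
\[(E^{-m}\Phi)\varphi(w)=\epsilon w,\qquad\epsilon\in A^\times.\]

Let $\mathfrak m$ be the maximal ideal of $A$. If $w\equiv0$ modulo $\mathfrak m^r$, this equation gives $w\equiv0$ modulo $\mathfrak m^{pr}$. Since $w\ne0$, it follows that $w\not\equiv0$ modulo $\mathfrak m$.

Reducing the equation modulo $\mathfrak m$, we see that the operator $p^{-m}b_x\sigma$ on $\Lambda_W$ is not nilpotent modulo $p$. So $m$ is a slope of $b_x\sigma$. The least slope is $-\lan\chi,\nu\ran$, whence $\lan\chi,\nu\ran\ge\lan\chi,\mu\ran=\lan\chi,\ov\mu\ran$. This says
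\[\sum_{\alpha\in I}m_\alpha\lan\chi,\alpha^\vee\ran\le0,\]
which forces $I\subset J$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $H\subset G^{sc}(\Z_p)$ be the closed subgroup generated by the $\Gamma$-conjugates of $U(\Z_p)$. Since $\Gamma^0$ is normal in $\Gamma$, Propositions \ref{P:inertia} and \ref{P:upper} give
\[\rho(H)\subset\Gamma^0\subset\rho(N'(\Z_p)).\]
Over $\Q_p$, each $\Gamma$-conjugate of $U$ is connected, and its $\Z_p$-points are Zariski dense. So it lies in the identity component of $\rho^{-1}\rho(N'_{\Q_p})$, which is $N'_{\Q_p}$. Thus $H\subset N'(\Z_p)$.

Take $y$ and $J$ as in Proposition \ref{P:group}. By part (1) of that proposition and Proposition \ref{P:HN}, we have $I\subset J$. By part (2), $H$ maps onto $N'(\Z/p^n)$ for every $n$. So $H=N'(\Z_p)$ and $\Gamma^0=\rho(N'(\Z_p))$. Lemma \ref{L:tilt} completes the proof.
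\end{proof}

As a first consequence we recover a result of Gleason \cite{Gl}, without using the connectedness of affine Deligne-Lusztig varieties or of period domains.

\begin{corollary}\label{C:tower}
If $(b,\mu)$ is Hodge-Newton irreducible, then $G^{sc}(\Q_p)$ acts trivially on $\varprojlim_K\pi_0(\M_{K,C})$.
\end{corollary}

\begin{proof}
Let $K$ be normal in $G(\Z_p)$. Every component of $\M_{K,C}$ contains a point defined over $\ov L$, hence a component of the preimage of some tube. So it is stable under the normal subgroup $\Gamma_b=\rho(G^{sc}(\Z_p))$. The kernel of the action of $G(\Q_p)$ on the limit therefore contains all $G(\Q_p)$-conjugates of $\Gamma_b$. These contain all relative root groups, which generate $G^{sc}(\Q_p)$.
\end{proof}

\section{Applications to Shimura varieties and K3 surfaces}
In this section $p>2$.

\subsection{Integral models at deeper level}
Consider a Shimura datum of abelian type, unramified at $p$, and a neat level $K^p$. As usual we assume that the center has the same split rank over $\Q$ and over $\mathbb R$, so that the tower at $p$ is a $G(\Z_p)$-torsor. Let $S$ be Kisin's integral canonical model \cite{Ki} over $W$. By \cite{IKY}, the completed local ring of $S$ at $x\in S(k)$ is the universal deformation ring $R_x$ of Theorem \ref{T:Ito}, compatibly with the $G(\Z_p)$-torsors on the generic fibers. Here $\mu$ is normalized to be the type of the $F$-crystal at $x$.

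\begin{proof}[Proof of Theorem \ref{T:global}]
Let $L'/L$ be finite, and let $S'$ be the normalization of $S_{\Ol_{L'}}$ in $\Sh_{KK^p,L'}$. By excellence, the completion of $S'$ along its fiber over $x$ is given by a product of normal complete local domains, one for each point of the fiber. Each factor has connected generic fiber by \cite{dJ} Theorem 7.4.1. So the fiber is the set of connected components of the level $K$ cover of the tube over $L'$. For $L'$ large these components have rational points, hence are geometrically connected. Now apply Theorem \ref{T:main}.
\end{proof}

By Stein factorization, the same double cosets index the connected components of the fiber over $x$ in \emph{any} normal flat model of $\Sh_{KK^p,L'}$ which is proper over $S_{\Ol_{L'}}$, for such $L'$.

\subsection{Siegel varieties}

\begin{proof}[Proof of Corollary \ref{C:intro} (1)]
Let $f$ be the $p$-rank of $A$, and $\nu_1\ge\dots\ge\nu_{2g}$ its slopes. Number the simple roots $\alpha_1,\dots,\alpha_g$ as usual. Then $m_{\alpha_i}=\sum_{j\le i}(1-\nu_j)$, which is positive exactly when $i>f$. So $N_b$ is the pointwise stabilizer in $\Sp_{2g}$ of an isotropic summand of rank $f$. By Theorem \ref{T:global}, over $\Ol_{\ov L}$ the fiber above $(A,\lambda)$ is a transitive $\Sp_{2g}(\Z/p^n)$-set with stabilizer $N_b(\Z/p^n)$.

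Since $\A(p^n)$ is normal and the universal $p^n$-torsion is finite, the level structure extends to a homomorphism over $\A(p^n)$. Each point of the fiber thus gives a map $(\Z/p^n)^{2g}\to A[p^n](k)$. Lifting the point to $\Ol_{\ov L}$ identifies this map with the reduction map on $p^n$-torsion. So it is surjective, and its kernel is the connected part, which is coisotropic.

Such surjections are dual to isotropic frames of rank $f$. They form a transitive $\Sp_{2g}(\Z/p^n)$-set with stabilizer $N_b(\Z/p^n)$. An equivariant map between finite transitive sets of the same size is bijective. The bijection factors through the fiber over $W[\zeta_{p^n}]$, which is a quotient of the fiber over $\Ol_{\ov L}$. So the assertion holds over $W[\zeta_{p^n}]$.
\end{proof}

\subsection{K3 surfaces}

\begin{proof}[Proof of Corollary \ref{C:intro} (2)]
By \cite{MP} section 5, the integral Kuga-Satake map to the canonical model for $\SO(2,19)$ is \'etale. It identifies the Tate twisted primitive cohomology with the local system of the standard representation. So Theorem \ref{T:main} applies with $G=\SO_{21}$ and $\mu=(1,0,\dots,0)$.

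If $h=\infty$, then $\nu=0$ and $I=\Delta$, so $N_b=\mathrm{Spin}_{21}$. If $h<\infty$, then $\nu=(1/h,\dots,1/h,0,\dots,0)$ with $h$ nonzero entries. In this case $I=\{\alpha_1,\dots,\alpha_{h-1}\}$, and the roots pairing negatively with $\nu$ are those of $U_h$. Hence $N_b=\SL_h\ltimes U_h$.
\end{proof}

\end{document}
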